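\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\bR}{\mathbf R}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cotor}{Cotor}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sgn}

\title{Secondary homological stability of slope one for integral symplectic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

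\begin{document}

\begin{abstract}
We prove that the relative homology groups $H_d(\Sp_{2g}(\Z),\Sp_{2g-2}(\Z);\Z)$ are periodic under $(g,d)\mapsto(g+3,d+2)$ throughout the range $d<g$. The same holds over $\Z/2^e$, and in particular for the finite groups $\Sp_{2g}(\F_2)$.

We deduce this from a complete computation of Randal-Williams's stability Hopf algebra for these groups. Modulo $2$, it is an exterior algebra on generators of genus $1$ and $3$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Charney \cite{Cha87} proved that the homology $H_d(\Sp_{2g}(\Z);\Z)$ is independent of $g$ when $d$ is below roughly $g/2$. This was extended to more general rings by Mirzaii--van der Kallen \cite{MvdK02}, and the constant was sharpened by van der Kallen--Looijenga \cite{vdKL11}. More recently, Sierra--Wahl \cite{SW24} raised the slope from $1/2$ to $2/3$. Slope $1$ is available with rational coefficients \cite{Tsh19}, and for symplectic groups over fields other than $\F_2$ \cite{SpW20}.

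However, these results do not describe the integral homology over $\Z$ or $\F_2$ between the slopes $2/3$ and $1$. Instability does occur on the line of slope $2/3$: the sign character of $\Sp_4(\F_2)\cong S_6$ does not extend to genus $3$.

For mapping class groups, Galatius--Kupers--Randal-Williams \cite{GKRW19} discovered that the relative homology groups just outside the stable range are periodic. They proved this \textit{secondary homological stability} with slope $3/4$ integrally and $4/5$ rationally. Sierra \cite{Sie22} proved a theorem of this kind, with $\F_2$ coefficients, for the subgroups of $\Sp_{2g}(\Z)$ preserving a quadratic refinement. Randal-Williams \cite{RW25} then showed in great generality that mod $p$ homology has a sequence of higher order stability theorems with slopes tending to $1$. The sequence may be infinite, and his theorem does not identify its terms. They are governed by a \textit{stability Hopf algebra}, and he raises the problem of computing this in examples. He notes that it is completely known for very few natural families, and that it then usually has a single generator.

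We solve this problem for the symplectic groups over $\Z$ and $\Z/2^e$. It turns out that a single integral secondary stabilization map accounts for all of the instability below slope $1$.

\subsection{Main homological theorem}
Throughout the paper, $\cO$ is either $\Z$ or $\Z/2^e$ with $e\ge1$, and $G_g\coloneqq\Sp_{2g}(\cO)$. We read $H_d(G_g,G_{g-1})$ as $H_d(G_0)$ when $g=0$, and as zero when $g<0$.

\begin{theorem}\label{thm: main}
There are maps
\[
\varphi\colon H_{d-2}(G_{g-3},G_{g-4};\Z)\longrightarrow H_d(G_g,G_{g-1};\Z)
\]
which are surjections for $d\le g-1$ and isomorphisms for $d\le g-2$.
\end{theorem}

We remark that some restriction on the ring is needed. Over $\F_2\times\F_2$, the group $H_2(G_3,G_2;\Z)$ surjects onto $(\Z/2)^2$, so the statement already fails at $(g,d)=(3,2)$. We do not address whether the slope $1$ is optimal.

\subsubsection{The stability Hopf algebra}
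Let $k$ be a prime field. Block sum makes $\bR\coloneqq\bigoplus_{g\ge0}C_*(G_g;k)$ a differential graded algebra with an extra grading by genus. Following \cite{RW25}, its stability Hopf algebra is the diagonal part of the homology of its bar construction,
\[
\Delta=\bigoplus_{g\ge0}\Delta_g,\qquad \Delta_g\coloneqq H_{g,g}\big(k\otimes^{\mathbf L}_{\bR}k\big).
\]
Theorem \ref{thm: main} will follow from the next computation.

\begin{theorem}\label{thm: hopf}
We have $\Delta=\bigwedge(y_1,y_3)$ if $k=\F_2$, and $\Delta=\bigwedge(y_1)$ otherwise. Here $y_i$ is a primitive element of genus $i$.
\end{theorem}

\subsection{Applications}
Iterating $\varphi$, we find that a relative homology group with $d<g$ depends only on its distance from the line of slope $2/3$.

\begin{corollary}\label{cor: periodic}
Let $d<g$ and $n=3d-2g$. Then $H_d(G_g,G_{g-1};\Z)$ vanishes if $n<0$. If $n\ge0$, it is a finite $2$-group which is isomorphic to $H_{n+2}(G_{n+3},G_{n+2};\Z)$ and is a quotient of $H_n(G_n,G_{n-1};\Z)$.
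\end{corollary}

For example, for all $j\ge1$:
\begin{itemize}
\item The group $H_{2j}(G_{3j},G_{3j-1};\Z)$ is a nontrivial cyclic $2$-group independent of $j$.
\item The group $H_{2j+1}(G_{3j+1},G_{3j};\Z)$ is cyclic of order dividing $4$ and independent of $j$.
\end{itemize}

Our method also covers the groups $J_g^n\coloneqq(\cO^{2g})^n\rtimes G_g$. Over $\Z$, these are the orbifold fundamental groups of the fiber powers of the universal principally polarized abelian variety.

\begin{corollary}\label{cor: jacobi}
For every $n\ge0$, Theorem \ref{thm: main} holds in the same range with $J^n_g$ in place of $G_g$.
\end{corollary}

\subsection{Outline of the proof}
We view the chains of $J_g^n$ as a module over $\bR$ and study its generators in bidegree $(g,g)$. The group $J_g^{n+1}$ acts by affine transformations on $\cO^{2g}$. Its action on affine isotropic simplices expresses these generators in terms of those of $J_g^n$ and those of smaller genus. The input is a connectivity theorem, which we prove in Section \ref{sec: connectivity} by a Euclidean algorithm on the values of the symplectic form.

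On its own, this recursion produces potential generators in every genus. The key step is to allow simplices which fail to be isotropic at a single vertex. We show in Section \ref{sec: spectral} that they contribute no generators on the diagonal, and in Section \ref{sec: diagonal} that they supply relations in all large genera. After one calculation in genus $3$, the recursion stops. Finally, in Section \ref{sec: proofs} we pass from the Hopf algebra to secondary stability.

\section{Preliminaries}

\subsection{Symplectic modules and stabilizers}
Let $V_g=\cO^{2g}$ have symplectic basis $e_1,f_1,\ldots,e_g,f_g$, where $\langle e_i,f_i\rangle=1$. A \textit{partial basis} is a basis of a direct summand. A submodule isometric to $V_h$ is \textit{hyperbolic of genus $h$}. We use two standard facts: a hyperbolic submodule splits off with hyperbolic orthogonal complement, and an isotropic partial basis extends to a symplectic basis. For a finitely generated free $\cO$-module $U$, we write
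\[
J_g(U)\coloneqq(V_g\otimes U)\rtimes G_g.
\]

\begin{definition}
A summand $D\subseteq V_g$ of rank $r$ is \textit{almost isotropic} if $D\cong V_1\perp D'$ with $D'$ isotropic. In this case we put $\gamma=r-1$. If instead $D$ is isotropic, we put $D'=D$ and $\gamma=r$.
\end{definition}

In both cases, $\gamma$ is the least genus of a hyperbolic submodule containing $D$, and any isometry between two such summands extends to $V_g$. So we may take $D\subseteq V_\gamma$ and write $V_g=V_{g-\gamma}\perp V_\gamma$, which gives $D^\perp=V_{g-\gamma}\oplus D'$. Let $F_g(D)\subseteq G_g$ be the pointwise stabilizer of $D$, and set
\[
S_g(U,D)\coloneqq(V_g\otimes U)\rtimes F_g(D),\qquad S^\circ_g(U,D)\coloneqq(D^\perp\otimes U)\rtimes F_g(D).
\]

\begin{lemma}\label{lem: stabilizer}
The subgroup $S_g^\circ(U,D)$ is normal in $S_g(U,D)$ with quotient $\Hom(D,U)$. It is a central extension of $J_{g-\gamma}(U\oplus D')$ by a group independent of $g$. If $D$ is isotropic, then conjugation by $V_\gamma\otimes U$ acts on $J_{g-\gamma}(U\oplus D)$ through the shears
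\[
(x,d)\mapsto(x+\ell(d),d),\qquad \ell\in\Hom(D,U),
\]
and conjugation by the Levi subgroup $\GL(D)\subseteq G_\gamma$ acts through its action on $D$.
\end{lemma}

\begin{proof}
The first statement holds since $F_g(D)$ acts trivially on $V_g/D^\perp=D^*$.

An element $\alpha\in F_g(D)$ induces an automorphism $\bar\alpha$ of $D^\perp/D'=V_{g-\gamma}$. For $\xi\in V_\gamma$, the class $a_\alpha(\xi)$ of $\alpha\xi-\xi$ in $D^\perp/D'$ depends only on the image of $\xi$ in $V_\gamma/D=(D')^*$. This defines a homomorphism
\[
F_g(D)\to J_{g-\gamma}(D'),\qquad\alpha\mapsto(a_\alpha,\bar\alpha).
\]
It is onto, because $F_g(D)$ contains $G_{g-\gamma}$ and the maps $x\mapsto x+\langle x,d\rangle v+\langle x,v\rangle d$ for $v\in V_{g-\gamma}$ and $d\in D'$. Its kernel is $F_\gamma(D)$, whose elements have the form $1+\nu$ with $\nu\colon V_g/(D')^\perp\to D'$. They commute with $F_g(D)$ and fix $D^\perp$. Together with the projection $D^\perp\otimes U\to V_{g-\gamma}\otimes U$, this gives the central extension, with kernel $(D'\otimes U)\times F_\gamma(D)$.

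Lastly, conjugating $\alpha$ by $\xi\otimes x$ multiplies it by $(\xi-\alpha\xi)\otimes x$. This maps to $-a_\alpha(\xi)\otimes x$, as claimed. The statement about $\GL(D)$ follows from the naturality of $a_\alpha$.
\end{proof}

\subsection{Chains and modules}
We use normalized bar complexes, with coefficients in a prime field $k$ unless we say otherwise. For a complex $M=\bigoplus_{g\ge0}M(g)$ graded by genus, we write $H_{g,d}(M)=H_d(M(g))$, and $M[a,b]$ denotes the shift raising bidegrees by $(a,b)$.

\begin{definition}
We say that $M$ has \textit{excess $\ge c$ in genus $g$} if $H_{g,d}(M)=0$ for $d<g+c$. We omit the genus if this holds for all $g$.
\end{definition}

A \textit{system of groups} $\Gamma$ is a sequence $(\Gamma_g)_{g\ge g_0}$ with associative and unital homomorphisms $G_h\times\Gamma_g\to\Gamma_{h+g}$. The groups above form systems, where the new hyperbolic summand is always added on the left. The shuffle product makes $\bigoplus_gC_*(\Gamma_g)$ a left $\bR$-module, which we also call $\Gamma$.

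For a left $\bR$-module $M$, we let
\[
QM\coloneqq k\otimes_{\bR}^{\mathbf L}M,\qquad B\coloneqq Qk,
\]
both computed by the bar construction. Note that $Q\bR\simeq k$. Filtering $M$ by genus, we see that
\begin{equation}\label{eqn: filtration}
(QM)(g)\text{ has a finite filtration with graded pieces }B(g-h)\otimes M(h),\quad 0\le h\le g.
\end{equation}
The groups that we will compute are
\[
P_g(U)\coloneqq H_{g,g}(QJ(U)).
\]
They are functorial in $U$, and we have $P_0(U)=k$ and $P_g(0)=0$ for $g>0$.

In the next lemma, a kernel or quotient is called constant if the structure maps identify its values in all genera and the groups $G_h$ map trivially to the quotient.

\begin{lemma}\label{lem: extensions}
Fix a bidegree $(g,d)$.
\begin{enumerate}[(a)]
\item Let $\widetilde\Gamma\to\Gamma$ be a central extension of systems with constant kernel. Then $H_{g,*}(Q\widetilde\Gamma)$ vanishes below degree $d$ if and only if $H_{g,*}(Q\Gamma)$ does. In that case $H_{g,d}(Q\widetilde\Gamma)\to H_{g,d}(Q\Gamma)$ is an isomorphism.
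\item Let $\Gamma^\circ\subseteq\Gamma$ be a system of normal subgroups with constant quotient $\Pi$. If $H_{g,*}(Q\Gamma^\circ)$ vanishes below degree $d$, then so does $H_{g,*}(Q\Gamma)$, and $H_{g,d}(Q\Gamma)=H_{g,d}(Q\Gamma^\circ)_\Pi$. The same holds after twisting by a character of $\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), let $Z$ be the kernel. The classifying space of $\Gamma_g$ is the homotopy quotient of that of $\widetilde\Gamma_g$ by the connected group $K(Z,1)$. In (b), it is the homotopy quotient of that of $\Gamma_g^\circ$ by $\Pi$. These actions commute with the module structures, and $Q$ commutes with homotopy orbits. Both parts now follow from the homotopy orbit spectral sequence, applied in the lowest nonzero degree.
\end{proof}

\subsection{Connectivity results}
We will need two known results. The first is van der Kallen's theorem, specialized to rings of stable rank at most $2$, such as $\cO$. It is originally stated for a poset of ordered sequences, of which the simplicial complex below is a retract.

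\begin{theorem}[{\cite[Theorem 2.6]{vdK80}, see also \cite{MvdK02}}]\label{thm: vdk}
Let $b_1,\ldots,b_{n+1}$ be a partial basis of a free $\cO$-module $V$ of finite rank, and let $W\subseteq V$ be a summand of rank $r$. Then the complex of subsets of $b_{n+1}+\cO b_1+\cdots+\cO b_n$ which map bijectively to a partial basis of $V/W$ is $(n-r-3)$-connected.
\end{theorem}

The second is the bad simplex argument. Suppose that some simplices of a complex $Z$ are declared \textit{bad}, so that the union of two bad faces of a simplex is bad. Let $X\subseteq Z$ consist of the simplices with no bad face. The \textit{good link} of a bad simplex $\sigma$ consists of those $\tau$ in its link for which every bad face of $\sigma\cup\tau$ lies in $\sigma$. We write $|\sigma|$ for the number of vertices.

\begin{lemma}[{\cite[Section 2.1]{HV17}}]\label{lem: bad}
If the good link of each bad simplex $\sigma$ is $(n-|\sigma|)$-connected, then the pair $(Z,X)$ is $n$-connected.
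\end{lemma}

\section{Connectivity of isotropic arc complexes}\label{sec: connectivity}

In this section we prove the connectivity theorem on which the recursion rests. Vectors pairing to $1$ with a fixed vector are the algebraic arcs of \cite{SW24}. We require them to be pairwise orthogonal, in analogy with the ordered arc systems used in proofs of Harer stability. Over prime fields, a closely related coset poset was shown to be spherical by Okay \cite{Oka16}. The use of a Euclidean norm in such arguments goes back to Maazen, see \cite{vdKL11}.

\begin{definition}
Let $W\subseteq V=V_n$ be a summand and $\phi\colon W\to\cO$ a surjective linear map. Put
\[
A\coloneqq\{u\in V\mid\langle u,w\rangle=\phi(w)\text{ for all }w\in W\}.
\]
Let $Z(W,\phi)$ be the complex of subsets of $A$ which map bijectively to a partial basis of $V/W$, and let $X(W,\phi)$ be the subcomplex of pairwise orthogonal subsets. We set
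\[
m(W,\phi)\coloneqq n-\rk W+h,
\]
where $h$ is the largest genus of a hyperbolic submodule of $\ker\phi$.
\end{definition}

\begin{theorem}\label{thm: connectivity}
The complex $X(W,\phi)$ is $(m(W,\phi)-1)$-connected.
\end{theorem}

We first prove the same bound without the orthogonality condition.

\begin{lemma}\label{lem: ambient}
The complex $Z(W,\phi)$ is $(m(W,\phi)-1)$-connected.
\end{lemma}

\begin{proof}
Write $m=m(W,\phi)$, which we may assume is nonnegative. Let $H\subseteq\ker\phi$ be hyperbolic of genus $h$. Since $A\subseteq H^\perp$, the complex is unchanged if we replace $V$ and $W$ by $H^\perp$ and $W\cap H^\perp$. After doing so, $W$ has some rank $r$ and $V$ has genus $r+m$. Thus $A$ is a coset of the summand $W^\perp$, which has rank $r+2m$. As $\phi$ is surjective, Theorem \ref{thm: vdk} applies and gives connectivity $2m-3$. This suffices for $m\ge2$.

For $m=0$, we need a point at which the affine map $A\to V/W$ is nonzero modulo every prime. Over a residue field, the zero locus of this map is $A\cap W$. If this is nonempty, then $W$ is not isotropic over that field, since $\phi\ne0$. The locus is then a coset of the radical of $W$, so it has codimension at least $2$ in $A$.

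For $m=1$, the complex is nonempty by Theorem \ref{thm: vdk}, and we show that any vertices $u_1,u_2$ have a common neighbor. We need a point at which both maps $A\to V/(W+\cO u_i)$ are nonzero modulo every prime. Over a residue field, each zero locus is a coset of the kernel of the nonzero map $W\oplus\cO u_i\to W^*$. It has dimension at most $r$, so it again has codimension at least $2$.

In both cases we must avoid at most two affine subspaces of codimension at least $2$ over each residue field. This is clearly possible when $\cO$ is local. When $\cO=\Z$, identify $A$ with $\Z^a$ and consider the box $[1,N]^a$. A point of the box which fails does so modulo some prime $p\le CN$, where $C$ is independent of $N$. The number of such points is at most
\[
\sum_{p\le CN}2N^{a-2}\lceil N/p\rceil^2\le\Big(2\sum_pp^{-2}+o(1)\Big)N^a.
\]
Since $\sum_pp^{-2}<1/2$, a suitable point exists once $N$ is large.
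\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: connectivity}]
We use downward induction on $\rk W$. If $W=V$, then $m(W,\phi)<0$ and there is nothing to prove. In general, write $m=m(W,\phi)$.

For $c\in\cO$, let $|c|$ be the least absolute value of an integer representing $c$. Let $Z^N\subseteq Z(W,\phi)$ consist of the simplices in which $|\langle u,u'\rangle|\le N$ for all vertices $u,u'$. These exhaust $Z(W,\phi)$, and $Z^0=X(W,\phi)$. By Lemma \ref{lem: ambient}, it suffices to show that $(Z^N,Z^{N-1})$ is $m$-connected for each $N\ge1$.

Call a simplex $\sigma$ of $Z^N$ bad if each of its vertices has a pairing of norm $N$ with another of its vertices. Its good link $L$ consists of those $\tau$ in the link for which all pairings in $\sigma\cup\tau$ involving a vertex of $\tau$ have norm less than $N$. By Lemma \ref{lem: bad}, we need $L$ to be $(m-|\sigma|)$-connected.

Choose $u_0,u_1\in\sigma$ such that $c=\langle u_0,u_1\rangle$ has norm $N$, and choose $c'$ of norm $N-1$ with $c-c'=\pm1$. Let $W'$ be the direct sum of $W$ and the span of $\sigma$. Extend $\phi$ to $\phi'\colon W'\to\cO$ by sending $u_1$ to $c'$ and the other vertices of $\sigma$ to zero. Then $X(W',\phi')\subseteq L$.

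Let $H\subseteq\ker\phi$ be hyperbolic of maximal genus, and pick $f\in W\cap H^\perp$ with $\phi(f)=1$. The vectors $u_0$ and $u_1-c'f$ lie in $\ker\phi'$ and are orthogonal to $H$. Their pairing is $c-c'=\pm1$, so they span one more hyperbolic plane. Hence
\[
m(W',\phi')\ge m-|\sigma|+1,
\]
and $X(W',\phi')$ is $(m-|\sigma|)$-connected by induction.

It remains to pass from $X(W',\phi')$ to $L$. Now call a simplex $\tau$ of $L$ bad if each of its vertices $u$ either has $\langle u,-\rangle|_{W'}\ne\phi'$ or pairs nontrivially with another vertex of $\tau$. The simplices with no bad face form $X(W',\phi')$. The good link of $\tau$ is $X(W'',\phi'')$, where $W''$ is obtained by adjoining $\tau$ to $W'$ and $\phi''$ extends $\phi'$ by zero on $\tau$. We have $m(W'',\phi'')\ge m(W',\phi')-|\tau|$, so this link is $(m-|\sigma|-|\tau|)$-connected by induction. Lemma \ref{lem: bad} shows that $(L,X(W',\phi'))$ is $(m-|\sigma|)$-connected, and hence so is $L$.
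\end{proof}

We record the two cases that we use. Write $V_{g+1}=V_g\perp(\cO e\oplus\cO f)$ with $\langle e,f\rangle=1$, and take $\phi=\langle e,-\rangle$.

\begin{corollary}\label{cor: two complexes}
The complex $X_g\coloneqq X(\cO f,\phi)$ is $(g-1)$-connected. The complex $I_g\cong X(\cO e\oplus\cO f,\phi)$ of isotropic partial bases of $V_g$ is $(g-2)$-connected.
\end{corollary}

The second statement is known over $\Z$, see \cite{vdKL11}.

\section{Spectral sequences for affine simplices}\label{sec: spectral}

We now turn the connectivity theorem into upper bounds for $P_g(U)$ and $\Delta_g$. We work with a complex which receives a map from $X_g$ but has more simplices. We will not need to know its connectivity.

\subsection{Construction}
Define the \textit{area} of a triple $v,v',v''\in V_g$ to be $\langle v'-v,v''-v\rangle$.

\begin{definition}
Let $Y_g$ be the complex whose simplices are the sets $\{v_0,\ldots,v_r\}\subseteq V_g$ such that
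\begin{enumerate}[(i)]
\item the differences $v_1-v_0,\ldots,v_r-v_0$ form a basis of a summand $D$,
\item all areas lie in $\{0,1,-1\}$, and
\item all areas vanish after deleting at most one vertex.
\end{enumerate}
\end{definition}

By (ii) and (iii), the summand $D$ is isotropic or almost isotropic, and we use the same words for the simplex. The group $J_g(U\oplus\cO)$ acts on $Y_g$ through the affine group $V_g\rtimes G_g$, and we define an $\bR$-module
\[
\mathbf Y(U)\coloneqq\bigoplus_gC_*\big(J_g(U\oplus\cO);C_*(Y_g)\big).
\]
It maps to $J(U\oplus\cO)$ by the augmentation.

Next, let $\overline C_*(Y_g)$ be the quotient of $C_*(Y_g)$ by the simplices not containing $0$, and put
\[
\mathbf L\coloneqq\bigoplus_gC_*\big(G_g;\overline C_*(Y_g)\big).
\]
This module maps to $\mathbf L(0)=k$.

Filter both modules by the dimension $r$ of simplices. In a fixed genus $g$, we obtain spectral sequences
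\[
E^1_{r,q}(U)\Rightarrow H_{g,r+q}(Q\mathbf Y(U)),\qquad \overline E^1_{r,q}\Rightarrow H_{g,r+q}(Q\mathbf L).
\]

Let us describe their first pages. The orbit of an ordered simplex is determined by its areas, and it occurs exactly in the genera $g\ge\gamma$. Choose a representative in $V_\gamma$ containing $0$. Its pointwise stabilizer is $S_g(U,D)$ in the first case and $F_g(D)$ in the second. The setwise stabilizer extends this by a constant group of permutations of the vertices. By Shapiro's lemma, each graded piece is a sum of the modules of these setwise stabilizers, twisted by the sign character. On a class coming from a pointwise stabilizer, $d^1$ is the signed sum of the maps induced by its inclusions into the stabilizers of the faces.

There is one orbit of isotropic $r$-simplices. We represent it by $\{0,e_1,\ldots,e_r\}\subseteq V_r$ and call its span $D_r$. A permutation of its vertices is realized by an element of $\GL(D_r)$ followed by a translation in $D_r$, and such a translation centralizes $S_g(U,D_r)$.

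\subsection{Bounds on the diagonal}

\begin{proposition}\label{prop: recursion}
The complexes $B$ and $QJ(U)$ have excess $\ge0$. In genus $g\ge1$, both spectral sequences vanish in total degrees below $g$. Only isotropic simplices contribute in total degree $g$, where
\begin{align}
E^1_{r,g-r}(U)&=\big(P_{g-r}(U\oplus D_r)_{\Hom(D_r,U)}\otimes\sgn\big)_{S_{r+1}},\label{eqn: E1}\\
\overline E^1_{r,g-r}&=\big(P_{g-r}(D_r)\otimes\sgn\big)_{S_r}.\label{eqn: E1 bar}
\end{align}
Furthermore,
\begin{align}
\dim P_g(U\oplus\cO)&\le\dim P_g(U)+\sum_{r=1}^g\dim E^2_{r,g-r}(U),\label{eqn: P bound}\\
\dim\Delta_g&\le\sum_{r=1}^g\dim\overline E^2_{r,g-r}.\label{eqn: Delta bound}
\end{align}
\end{proposition}

\begin{proof}
The statement on excess is clear in genus $0$. Let $g\ge1$, and assume it in smaller genera.

An $r$-simplex with $r\ge1$ has $\gamma\ge1$. By Lemmas \ref{lem: stabilizer} and \ref{lem: extensions} and the induction hypothesis in genus $g-\gamma$, it contributes only in total degrees at least $r+g-\gamma$. This is $g$ for an isotropic simplex and $g+1$ for an almost isotropic one. The same lemmas give \eqref{eqn: E1} and \eqref{eqn: E1 bar} for $r\ge1$. The columns $r=0$ are $H_{g,*}(QJ(U))$ and $H_{g,*}(Q\bR)=0$ respectively.

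We first treat $B$. The isotropic simplices span a submodule $\mathbf I\subseteq\mathbf L$, whose coefficient complex is the shifted augmented chain complex of $I_g$. It has excess $\ge0$ by Corollary \ref{cor: two complexes}. Let $\mathbf I_+$ be the kernel of $\mathbf I\to k$. As it is concentrated in positive genus, \eqref{eqn: filtration} and induction show that $Q\mathbf I_+$ has excess $\ge0$ in genus $g$. Thus $H_{g,d}(Q\mathbf I)\to H_{g,d}(B)$ is onto for $d\le g$. This map factors through $H_{g,d}(Q\mathbf L)$. Hence $B$ has excess $\ge0$ in genus $g$, and \eqref{eqn: Delta bound} holds.

We now treat $QJ(U\oplus\cO)$ by induction on the rank of $U$, starting from $QJ(0)\simeq k$. With the notation of Corollary \ref{cor: two complexes}, let
\[
\widetilde J_g\coloneqq(V_g\otimes U)\rtimes F_{g+1}(\cO f),
\]
where the second factor acts through $G_g$. By Lemma \ref{lem: stabilizer}, this is a central extension of $J_g(U\oplus\cO)$ with constant kernel. It acts on $X_g$, and
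\[
X_g\to Y_g,\qquad e+v+cf\mapsto v,
\]
is an equivariant simplicial map. Indeed, for a simplex of $X_g$ the differences $v_i-v_0$ form a partial basis, and $\langle v_i,v_j\rangle=c_i-c_j$, so all areas vanish.

Let $\mathbf X=\bigoplus_gC_*(\widetilde J_g;C_*(X_g))$. The cofiber of $\mathbf X\to\widetilde J$ has excess $\ge1$ by Corollary \ref{cor: two complexes}. By \eqref{eqn: filtration}, this remains true in genus $g$ after applying $Q$. Now suppose that $d\le g$ and that $H_{g,*}(QJ(U\oplus\cO))$ vanishes below degree $d$. Using Lemma \ref{lem: extensions}(a), we obtain a surjection
\[
H_{g,d}(Q\mathbf X)\twoheadrightarrow H_{g,d}(Q\widetilde J)\xrightarrow{\ \sim\ }H_{g,d}(QJ(U\oplus\cO)).
\]
It factors through $H_{g,d}(Q\mathbf Y(U))$, which vanishes for $d<g$ by the above and the induction on rank. Increasing $d$ one step at a time, we find that $QJ(U\oplus\cO)$ has excess $\ge0$ in genus $g$. The case $d=g$ then gives \eqref{eqn: P bound}.
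\end{proof}

\section{Computation of the diagonal}\label{sec: diagonal}

In this section we solve the recursion of Proposition \ref{prop: recursion}. The results are as follows.

\begin{proposition}\label{prop: P}
If $k\ne\F_2$, then $P_g(U)=0$ for all $g>0$. If $k=\F_2$, then $P_g(U)=0$ for $g\ne0,2$, and there is a natural isomorphism $P_2(U)\cong U/2U$.
\end{proposition}

\begin{proposition}\label{prop: Delta}
We have $\dim\Delta_g\le1$ for all $g$. Moreover, $\Delta_g=0$ unless $g\in\{0,1\}$, or $k=\F_2$ and $g\in\{3,4\}$.
\end{proposition}

\subsection{Calculations in low genus}
The complex $QJ(U)(1)$ computes $H_*(J_1(U),G_1)$. The coinvariants of $V_1$ under the elementary matrices vanish, so
\begin{equation}\label{eqn: P1}
P_1(U)=(V_1\otimes U\otimes k)_{G_1}=0.
\end{equation}

For the rest of this subsection, take $k=\F_2$. We need to understand one face map. Let $D$ be isotropic with basis $d_1,d_2$, where $d_1$ is a standard basis vector in the last hyperbolic plane of $V_g$ and $d_2$ is one in the plane before it. The inclusions $F_g(D)\subseteq F_g(\cO d_1)$ induce
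\[
\partial\colon H_{3,2}(QF(D))\longrightarrow H_{3,2}(QF(\cO d_1))\cong P_2(\cO).
\]
Let $\rho\in\GL(D)$ be the linear part of a cyclic rotation of the triangle $\{0,d_1,d_2\}$. It permutes the lines spanned by $d_1$, $d_2$ and $d_1-d_2$.

\begin{lemma}\label{lem: nonzero}
The map $\partial$ is nonzero.
\end{lemma}

\begin{proof}
We detect it with the classical cocycle of theta characteristics. Define $q\colon V_2\to\F_2$ by
\[
q\Big(\sum_i a_ie_i+b_if_i\Big)=\sum_i(a_i+b_i+a_ib_i).
\]
For $\alpha\in G_2$, the function $v\mapsto q(\alpha v)+q(v)$ is additive. It follows that
\[
\theta\big((v,\alpha),(v',\alpha')\big)\coloneqq q(\alpha v')+q(v')
\]
is a $2$-cocycle on $J_2(\cO)$. It vanishes identically on $G_2$. It also vanishes identically on $G_1\times J_1(\cO)$, since the restriction of $q$ to the second plane is invariant under $\SL_2(\cO)$. So $\theta$ descends to the underived tensor product $k\otimes_{\bR}J(\cO)$, and defines a linear functional on $P_2(\cO)$.

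The image of $F_{g+1}(D)$ in $J_g(\cO)$ is $\Gamma_g\coloneqq d_2^\perp\rtimes F_g(\cO d_2)$, and the kernel is central and constant. By \eqref{eqn: P1} and Lemmas \ref{lem: stabilizer} and \ref{lem: extensions}, $H_{3,*}(QF(D))$ vanishes below degree $2$. Hence the source of $\partial$ is identified with
\[
H_{2,2}(Q\Gamma)=H_2(\Gamma_2,G_1\times\Gamma_1).
\]
In $V_2$ we may take $d_2=e_2$. Let $\alpha(x)=x+\langle x,e_2\rangle e_1+\langle x,e_1\rangle e_2$, which fixes $e_2$ and sends $f_1$ to $f_1-e_2$. Writing vectors for the corresponding translations, consider the bar chain
\[
z=[\alpha\,|\,f_1]+[f_1-e_2\,|\,\alpha]+[f_1\,|\,{-e_2}]
\]
of $\Gamma_2$. Its boundary is $[-e_2]$, which lies in $\Gamma_1$, so $z$ is a relative cycle. Finally,
\[
\theta(z)=q(f_1-e_2)+q(f_1)=1.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem: invariant}
We have $\partial\circ\rho=\partial$.
\end{lemma}

\begin{proof}
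Write $T(U)\coloneqq H_2(J_1(U),G_1)$. By \eqref{eqn: P1} and Lemmas \ref{lem: stabilizer} and \ref{lem: extensions}, the source of $\partial$ is $T(D)$, compatibly with $\rho$. The K\"unneth decomposition for $V_1\otimes D=V_1\times V_1$ gives
\[
T(D)\cong T(\cO d_1)\oplus T(\cO d_2)\oplus(V_1\otimes V_1\otimes\F_2)_{G_1},
\]
and the last summand is one-dimensional. Let $T_0\subseteq T(D)$ be the sum of the images of $T(\cO x)$ for $x\in\{d_1,d_2,d_1-d_2\}$. It is preserved by $\rho$ and has codimension at most one, so $\rho$ acts trivially on $T(D)/T_0$. It therefore suffices to show that $\partial$ kills $T_0$.

First let $x=d_2$ or $x=d_1-d_2$. Choose orthogonal hyperbolic planes containing $x$ and $d_1$ within the last two planes of $V_g$. The image of $T(\cO x)$ comes from the subgroups $F_{g-1}(\cO x)\subseteq F_g(D)$ acting trivially on the plane containing $d_1$. Their inclusions into $F_g(\cO d_1)$ factor through $G_{g-1}$. So the restriction of $\partial$ factors through $H_{2,2}(Q\bR)=0$.

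For $x=d_1$, the restriction of $\partial$ is induced by the map $J_1(\cO)\to J_2(\cO)$ which adds a plane on the right. Every class in $T(\cO)$ lifts to $H_2(J_1(\cO))$, because $G_1\to J_1(\cO)$ is split. Adding a plane on the right is conjugate to adding it on the left. The image of the lifted class is thus a multiple of the generator of $H_{1,0}(\bR)$, so it vanishes in $QJ(\cO)$.
\end{proof}

\subsection{Induction on the genus}

\begin{proof}[Proof of Proposition \ref{prop: P}]
We induct on $g$, with the case $g=1$ given by \eqref{eqn: P1}. If $k\ne\F_2$, the only possible term of \eqref{eqn: E1} with $r\ge1$ has $r=g$. It is the space of coinvariants of the sign representation, which is zero. So \eqref{eqn: P bound} gives $P_g(U)=0$.

Now let $k=\F_2$. For $g=2$, the term $r=1$ vanishes and the term $r=2$ is one-dimensional. So $\dim P_2(\cO^n)\le n$, and Lemma \ref{lem: nonzero} gives $P_2(\cO)=\F_2$. Since $P_2(0)=0$, the coordinate inclusions make $P_2(\cO)^n$ a summand of $P_2(\cO^n)$, and by dimension it is everything. Hence $P_2$ is an additive functor, and $P_2(U)\cong U/2U$.

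Let $g\ge3$. By \eqref{eqn: P bound}, we must show that $E^2_{r,g-r}(U)=0$ for $r\ge1$. By induction, only $r=g$ and $r=g-2$ can contribute.

\begin{itemize}
\item \textit{The term $r=g$.} The row $E^1_{*,0}(U)$ is spanned by the orbits of simplices with $\gamma=g$. Its differential is the simplicial boundary, with the faces having $\gamma<g$ omitted. Consider the almost isotropic simplex
\[
\{0,e_1,\ldots,e_g,w\},\qquad w=f_2+\cdots+f_g.
\]
The function $\langle-,w\rangle$ takes each of the values $0$ and $1$ at least twice on $\{0,e_1,\ldots,e_g\}$. Deleting one of these vertices therefore leaves an almost isotropic simplex with $\gamma=g-1$. Deleting $w$ leaves the generator of $E^1_{g,0}(U)$. So $E^2_{g,0}(U)=0$.

\item \textit{The term $r=g-2\ge2$.} The coinvariants of $(U\oplus D_r)/2$ under the shears are $D_r/2$. The differences of distinct vertices span $D_r/2$ and are permuted transitively by $S_{r+1}$. One of them is the sum of two others, so they all vanish in the coinvariants. So $E^1_{r,2}(U)=0$.

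\item \textit{The term $r=1$ when $g=3$.} Taking coinvariants under the shears shows that $E^1_{1,2}(U)=\F_2$ is the image of $E^1_{1,2}(0)$. We may therefore take $U=0$. By Lemma \ref{lem: nonzero}, there is a class $t\in H_{3,2}(QF(D_2))$ with $\partial t\ne0$. The three face maps of the isotropic triangle are $\partial$, $\partial\rho$ and $\partial\rho^2$. Lemma \ref{lem: invariant} gives $d^1t=3\,\partial t\ne0$. So $E^2_{1,2}(U)=0$.\qedhere
\end{itemize}
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: Delta}]
We insert Proposition \ref{prop: P} into \eqref{eqn: E1 bar} and apply \eqref{eqn: Delta bound}. If $k\ne\F_2$, the only possible term is $r=g$, and the sign kills it for $g\ge2$.

If $k=\F_2$, there is a one-dimensional term at $r=g$. When $g\ge3$, there is another at $r=g-2$, generated by the image of $P_2(\cO e_1)$.

The first term is a boundary for $g\ge2$. To see this, use the simplex $\{0,e_1,\ldots,e_g,w\}$ with $w=f_1+\cdots+f_g$. It stays almost isotropic when any $e_i$ is deleted, and the face opposite $0$ does not occur in $\mathbf L$.

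The second term is a boundary when $r\ge3$, that is, for $g\ge5$. Here we use the simplex $\{0,e_1,\ldots,e_r,w\}\subseteq V_r$ with $w=f_2+\cdots+f_r$. Its pointwise stabilizer contains the subgroup of $F_g(\cO e_1)$ acting trivially on $e_2,f_2,\ldots,e_r,f_r$. The generator of $P_2(\cO e_1)$ thus gives a class in $\overline E^1_{r+1,2}$. The face opposite $w$ sends this class to the generator of $\overline E^1_{r,2}$. The other faces are almost isotropic, so they contribute nothing in total degree $g$ by Proposition \ref{prop: recursion}.

In positive genus, this leaves at most one dimension in each of the genera $1$, $3$ and $4$.
\end{proof}

\section{Proofs of the homological theorems}\label{sec: proofs}

\subsection{From the Hopf algebra to vanishing lines}
That $\Delta$ controls vanishing lines is the main principle of \cite{RW25}. We give a direct argument for the precise form we need.

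Block sum is symmetric monoidal, so $\bR$ is an $E_\infty$-algebra. Hence $C\coloneqq H_{*,*}(B)$ is a connected, graded commutative Hopf algebra, and $H_{*,*}(QM)$ is a $C$-comodule for every $\bR$-module $M$. By Proposition \ref{prop: recursion}, $C$ vanishes below the diagonal, so $\Delta$ is a Hopf subalgebra. For a Hopf subalgebra $A\subseteq C$, we write $C/\!/A=C\otimes_Ak$.

\begin{lemma}\label{lem: cobar}
Suppose that $H_{*,*}(QM)$ is isomorphic as a $C$-comodule to a Hopf subalgebra $A\subseteq C$. Then, as a bigraded vector space, $H_{*,*}(M)$ is a subquotient of the tensor algebra on $(C/\!/A)_+[0,-1]$, where $+$ denotes the part of positive genus.
\end{lemma}

\begin{proof}
The bar-cobar resolution identifies $M$ with the cobar construction of the $B$-comodule $QM$. The filtration by cobar length is finite in each genus, and gives a spectral sequence
\[
\Cotor^C(k,A)\Rightarrow H_{*,*}(M).
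\]
By the Milnor--Moore theorem \cite[Section 4]{MM65}, $C$ is cofree over $C/\!/A$ and $A=C\,\square_{C/\!/A}\,k$. Change of rings gives $\Cotor^C(k,A)=\Cotor^{C/\!/A}(k,k)$. This is the homology of the reduced cobar complex of $C/\!/A$, which is the tensor algebra in the statement.
\end{proof}

Let $\sigma$ be the generator of $\bR$ in bidegree $(1,0)$, and let $\bR/\sigma$ be the cofiber of right multiplication by $\sigma$. It is a left module with $H_{g,d}(\bR/\sigma)=H_d(G_g,G_{g-1})$.

\begin{proof}[Proof of Theorem \ref{thm: hopf}]
The class $y_1=[\sigma]$ spans $\Delta_1$, and $y_1^2=0$ since $\Delta_2=0$. With Proposition \ref{prop: Delta}, this proves the theorem for $k\ne\F_2$.

For any $k$, the augmentation $\bR/\sigma\to k$ identifies $H_{*,*}(Q(\bR/\sigma))$ with $\bigwedge(y_1)$. Apply Lemma \ref{lem: cobar}. By Proposition \ref{prop: Delta}, the generators of the tensor algebra satisfy $d\ge g$, with the possible exception of $(3,2)$ and $(4,3)$ when $k=\F_2$. Therefore
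\begin{equation}\label{eqn: primary}
H_{g,d}(\bR/\sigma)=0\quad\text{for}\quad
\begin{cases}d<g&\text{if }k\ne\F_2,\\ 3d<2g&\text{if }k=\F_2,\end{cases}
\end{equation}
and $\dim H_{3,2}(\bR/\sigma)\le\dim\Delta_3\le1$.

Now let $k=\F_2$. The group $G_2$ surjects onto $\Sp_4(\F_2)\cong S_6$, while $G_3$ is a quotient of the perfect group $\Sp_6(\Z)$. Hence $H_2(G_3,G_2;\F_2)\ne0$, and so
\begin{equation}\label{eqn: H32}
\dim H_{3,2}(\bR/\sigma)=\dim\Delta_3=1.
\end{equation}
A generator $y_3$ of $\Delta_3$ is primitive because $\Delta_2=0$. The product $y_1y_3$ has nonzero reduced coproduct, so it spans $\Delta_4$. Proposition \ref{prop: Delta} leaves room for nothing else.
\end{proof}

\subsection{Secondary stability}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $\bR_\Z$ be the algebra of integral chains. Its homology is finitely generated in each bidegree, so we may apply the universal coefficient theorem to \eqref{eqn: primary} and \eqref{eqn: H32}. We find that $H_{g,d}(\bR_\Z/\sigma)=0$ for $3d<2g$, and that $H_{3,2}(\bR_\Z/\sigma)$ is a nontrivial cyclic $2$-group. Choose a generator $x$.

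We construct $\varphi$ by obstruction theory, as in \cite{GKRW19}. The class $x$ gives a module map $\bR_\Z[3,2]\to\bR_\Z/\sigma$. Since $\sigma x$ lies in $H_{4,2}(\bR_\Z/\sigma)=0$, it extends to
\[
\varphi\colon(\bR_\Z/\sigma)[3,2]\longrightarrow\bR_\Z/\sigma.
\]
Let $N_\Z$ be the cofiber. By the long exact sequence, the theorem says that $N_\Z$ has excess $\ge0$. It suffices to check this for $N=N_\Z\otimes\F_p$ at every prime $p$. For odd $p$ it follows from \eqref{eqn: primary}, because $N$ is built from $\bR/\sigma$ and $(\bR/\sigma)[3,3]$.

Let $p=2$. Then $H_{*,*}(QN)$ has a basis $1,z_1,z_3,z_4$, where $z_i$ has bidegree $(i,i)$. We claim that the comodule map to $C$ induced by $N\to k$ is an isomorphism onto $\Delta$. We already know that $z_1\mapsto y_1$.

By \eqref{eqn: primary} and the choice of $x$, the module $N$ has excess $\ge0$ in genera at most $3$. By \eqref{eqn: filtration}, so does $QN_+$, where $N_+$ is the kernel of $N\to k$. Hence $H_{3,3}(QN)\to\Delta_3$ is onto, and $z_3\mapsto y_3$.

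The coaction on $z_4$ contains the term $y_1\otimes z_3$, as one sees in the quotient comodule $H_{*,*}(Q(\bR/\sigma))[3,3]$. So the coproduct of its image contains $y_1\otimes y_3$, and that image is nonzero. This proves the claim.

Finally, $(C/\!/\Delta)_+$ lies in bidegrees with $d\ge g+1$. Lemma \ref{lem: cobar} now shows that $N$ has excess $\ge0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: periodic}]
The vanishing for $n<0$ was shown above, and the groups are finite $2$-groups by \eqref{eqn: primary}. For $n\ge0$, we have $(g,d)=(n+3j,n+2j)$ with $j=g-d\ge1$. In the sequence of maps $\varphi$ starting from bidegree $(n,n)$, Theorem \ref{thm: main} says that the first is onto and all later ones are isomorphisms. The two examples are the cases $n=0$ and $n=1$. For these we also use \eqref{eqn: H32} and the fact that $H_1(G_1;\Z)$ is a quotient of $H_1(\SL_2(\Z);\Z)=\Z/12$.
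\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: jacobi}]
Reversing the order of the hyperbolic planes is an anti-automorphism of $\bR_\Z$ which fixes $\sigma$. So we may regard $\varphi$ as a map of right modules. Tensoring it over $\bR_\Z$ with the integral chains of $J(\cO^n)$ gives the required maps. Modulo $p$, the cofiber is $N\otimes_{\bR}^{\mathbf L}J(\cO^n)$. If we filter $N$ by genus, then the graded pieces of this cofiber in genus $g$ are $N(h)\otimes QJ(\cO^n)(g-h)$. By Theorem \ref{thm: main} and Proposition \ref{prop: recursion}, they have no homology below degree $g$. The integral statement follows by the universal coefficient theorem.
\end{proof}

\begin{thebibliography}{GKRW19}

\bibitem[Cha87]{Cha87} R. Charney, \emph{A generalization of a theorem of Vogtmann}, J. Pure Appl. Algebra \textbf{44} (1987), 107--125.

\bibitem[GKRW19]{GKRW19} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES \textbf{130} (2019), 1--61.

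\bibitem[HV17]{HV17} A. Hatcher and K. Vogtmann, \emph{Tethers and homology stability for surfaces}, Algebr. Geom. Topol. \textbf{17} (2017), 1871--1916.

\bibitem[MM65]{MM65} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. \textbf{81} (1965), 211--264.

\bibitem[MvdK02]{MvdK02} B. Mirzaii and W. van der Kallen, \emph{Homology stability for unitary groups}, Doc. Math. \textbf{7} (2002), 143--166.

\bibitem[Oka16]{Oka16} C. Okay, \emph{Spherical posets from commuting elements}, arXiv:1608.01685.

\bibitem[RW25]{RW25} O. Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

\bibitem[Sie22]{Sie22} I. Sierra, \emph{Homological stability of spin mapping class groups and quadratic symplectic groups}, arXiv:2211.06219.

\bibitem[SW24]{SW24} I. Sierra and N. Wahl, \emph{Homological stability for symplectic groups via algebraic arc complexes}, arXiv:2411.07895.

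\bibitem[SpW20]{SpW20} D. Sprehn and N. Wahl, \emph{Homological stability for classical groups}, Trans. Amer. Math. Soc. \textbf{373} (2020), 4807--4861.

\bibitem[Tsh19]{Tsh19} B. Tshishiku, \emph{Borel's stable range for the cohomology of arithmetic groups}, J. Lie Theory \textbf{29} (2019), 1093--1102.

\bibitem[vdK80]{vdK80} W. van der Kallen, \emph{Homology stability for linear groups}, Invent. Math. \textbf{60} (1980), 269--295.

\bibitem[vdKL11]{vdKL11} W. van der Kallen and E. Looijenga, \emph{Spherical complexes attached to symplectic lattices}, Geom. Dedicata \textbf{152} (2011), 197--211.

\end{thebibliography}

\end{document}
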